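\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{quest}{Question}
\newcommand{\cato}{\operatorname{CAT}(0)}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{\Large CAT(0) groups with prescribed divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We realize a large class of computable functions as divergence functions of groups acting geometrically on CAT(0) square complexes. The class contains $r^\alpha$ for every polynomial-time computable real number $\alpha\ge2$. In particular, the gap between linear and quadratic divergence is the only gap among the divergence exponents of cocompactly cubulated groups.
\end{abstract}

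Each of the groups
\[
\Gamma_1=\langle z,t_1\mid [z,t_1]\rangle,\quad
\Gamma_2=\langle \Gamma_1,t_2\mid t_2^{-1}zt_2=t_1\rangle,\quad
\Gamma_3=\langle \Gamma_2,t_3\mid t_3^{-1}zt_3=t_2\rangle
\]
acts geometrically on a $\cato$ square complex. By work of Gersten \cite{Ger} and Macura \cite{Mac}, their divergence functions are $r$, $r^2$ and $r^3$. We show that the space between $r^2$ and $r^3$, and between any two higher consecutive powers, is filled by the divergence functions of other such groups, and that the function can be programmed in advance.

\begin{THM}\label{main}
Let $d\ge2$ be an integer, and let $e_1,e_2,\dotsc$ be a linear-time binary sequence with bounded runs. There is a group acting freely and cocompactly on a $\cato$ square complex whose divergence is the function $f_d$ given by
\[ f_d(2^n)=2^{dn+e_1+\dotsb+e_n}. \]
\end{THM}

\begin{COR}\label{powers}
Let $\alpha\ge2$ be a real number that can be computed to within $2^{-n}$ in time polynomial in $n$. Some group acting freely and cocompactly on a $\cato$ square complex has divergence $r^\alpha$. This applies to every real algebraic number $\alpha\ge2$, and to $e$ and $\pi$.
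\end{COR}

For $0<\rho\le1/2$, let $\delta_\rho(r)$ be the least number such that any two elements of length $r$ are joined in the Cayley graph by a path of length at most $\delta_\rho(r)$ outside the open ball $B(1,\rho r)$. The group has \emph{divergence $F$} if $\delta_\rho\asymp F$ for each $\rho$, where $\asymp$ is equality up to multiplicative constants. A sequence is \emph{linear-time} if a multitape Turing machine prints its first $n$ terms in $O(n)$ steps. It has \emph{bounded runs} if for some $L$ no $L+1$ consecutive terms are equal. We extend $f_d$ so that $\log f_d(r)$ is piecewise linear in $\log r$.

Gromov expected divergence in non-positive curvature to be linear or exponential \cite{Gro}. After Gersten's quadratic example, Macura \cite{Mac} and Behrstock--Dru\c tu \cite{BD} produced $\cato$ groups with each integer exponent. Behrstock and Dru\c tu asked whether a $\cato$ group can have divergence strictly between $r^n$ and $r^{n+1}$, and more broadly which functions occur \cite[Questions 1.3 and 1.4]{BD}. For one-ended right-angled Coxeter groups only polynomials and the exponential occur \cite{Lev}. The closest results to ours are those of Brady and Tran, who obtained a dense set of exponents in $[2,\infty)$ for finitely presented groups \cite{BT1}, and then for finitely presented subgroups of $\cato$ groups \cite{BT2}. They asked whether a $\cato$ group can itself have divergence that is neither polynomial nor exponential \cite[Question 1.1]{BT2}.

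Our results answer both existence questions, in every interval $(n,n+1)$ with $n\ge2$. They also identify the possible exponents for cocompactly cubulated groups, up to the difference between computability and efficient computability. Indeed, such a group has linear or at least quadratic divergence \cite{CS,KL}. Moreover, if a group with solvable word problem has divergence $r^\alpha$, then $\delta_{1/2}$ is computable, and hence so is $\alpha$. There need not be an exponent at all: alternating the blocks $(001)^{2^j}$ and $(011)^{2^j}$ gives a $\cato$ group for which $\log\delta_{1/2}(r)/\log r$ has no limit. We do not obtain a classification of all divergence functions, and our method leaves the following open.

\begin{quest}
Is $r^2\log r$ the divergence of a $\cato$ group?
\end{quest}

\begin{quest}
Can a virtually compact special group have divergence $r^\alpha$ with $2<\alpha<3$?
\end{quest}

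Our gluing resembles Lyman's construction of $\cato$ free-by-cyclic groups \cite{Lym}. She adds stable letters one at a time, each of which either commutes with an older word or conjugates two elements already known to have the same translation length. The Bridson--Haefliger gluing condition then holds automatically. Similar moves appear here. Letters that commute with \emph{two} older words lay a chain of flats along each coset of an arbitrary finitely generated subgroup, and these cosets become inexpensive routes around a ball. A version of the Rips construction \cite{Rip,Wis98} lets us control by a machine how often a path must change cosets. This gives the case $d=2$, which is the main work. A cyclic hierarchy then raises $d$; the hierarchy we use is Macura's, which Brady and Tran employed for the same purpose. The idea of prescribing an asymptotic invariant by a machine comes from the work of Sapir--Birget--Rips on Dehn functions \cite{SBR}.

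Section~\ref{construction} describes the hierarchy and the complex at its base. In Section~\ref{proofs} we deduce the results from one lemma about finitely presented groups, which we prove last.

\section{Towers and the Construction}\label{construction}

\subsection{Square Complexes}
The \emph{link} of a presentation has a vertex for each generator and each inverse generator, and an edge, or \emph{corner}, joining $x^{-1}$ to $x'$ for each cyclic subword $xx'$ of a relator. A \emph{square presentation} is a finite presentation whose relators have length four and whose link has no cycle of length less than four. Its Cayley graph is the $1$-skeleton of a $\cato$ square complex. We measure distance in this graph. An \emph{$x$-line} is a coset of $\langle x\rangle$ together with its $x$-edges.

We use standard facts about such complexes; see \cite{Wis12}. A subpresentation whose link is a full subgraph gives convex subcomplexes. Thus $x$-lines are convex when $x$ and $x^{-1}$ are not adjacent in the link, and a relator $[z,y]$ gives convex flats. A convex subcomplex $Y$ has a $1$-Lipschitz \emph{gate} map $\pi$, with $d(g,q)=d(g,\pi(g))+d(\pi(g),q)$ for $q\in Y$. Hence a ball that meets $Y$ does so in a ball of no larger radius. If $Y'$ is also convex, then either $\pi(Y')=Y\cap Y'$, or the two are disjoint and are joined by a product $\pi(Y')\times[0,n]$ with $n\ge1$.

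Throughout, $c$ denotes a positive constant that may change from line to line. Let $F$ be one of the $f_d$, and let $t$ be a generator with convex lines. Since $F(2r)=O(F(r))$, the following two properties together imply that the divergence is $F$.
\begin{itemize}
\item[$(U_F)$] Two vertices at distance at most $r$, lying outside a ball of radius at most $r$, are joined outside that ball by a path of length $O(F(r))$.
\item[$(L_F)$] A path outside $B(1,r)$ from a vertex of $\langle t\rangle$ to a vertex whose gate in $\langle t\rangle$ is $1$ has length at least $cF(r)$.
\end{itemize}

\subsection{Climbing a Cyclic Hierarchy}
A path from $t_3^{-r}$ to $t_3^r$ in $\Gamma_3$ crosses $2r$ strips, and between consecutive strips it must get around a ball in a copy of $\Gamma_2$. This is why each storey of Macura's tower multiplies divergence by $r$. We need the same conclusion over a general base.

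\begin{lem}\label{tower}
Let $G$ have a square presentation with distinct generators $z,y,t$, in which $[z,y]$ is a relator and $t,t^{-1}$ are at distance at least three in the link. Suppose $(U_F)$ and $(L_F)$ hold for $F=f_d$. Then
\[ G'=\langle G,t'\mid t'^{-1}zt'=t\rangle \]
satisfies the same hypotheses with $t'$ and $f_{d+1}$ in place of $t$ and $f_d$.
\end{lem}

\begin{proof}
The new corners join $t'$ to $z^{\pm1}$ and $t'^{-1}$ to $t^{\pm1}$. Neither $z,z^{-1}$ nor $t,t^{-1}$ are adjacent, so the assertions about the link hold and $G$ is convex in $G'$.

Fix a ball $B$ of radius at most $r$. For each vertex $q$, choose $\hat q\notin B$ on the $z$-line through $q$, within distance $O(r)$ of $q$, with $\hat q=q$ if $q\notin B$. If $x$ is a generator of $G$, then $(U_F)$ in $qG$ joins $\hat q$ to $\widehat{qx}$ outside $B$ with length $O(F(r))$. For $x=t'$, choose $n=O(r)$ so that $qz^n$ and $qz^nt'$ lie outside $B$, and apply $(U_F)$ in both $qG$ and $qt'G$. Concatenating along a geodesic proves $(U_{rF})$.

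For the lower bound we first work in $G$. Let $\ell$ be a $t$-line with gate map $\pi$. If a convex subcomplex $Y$ contains no edge of $\ell$, then $\pi(Y)$ has diameter at most one, since otherwise $t$ and $t^{-1}$ would have a common neighbor in the link. It follows that for all vertices $o,q$,
\begin{equation}\label{gate}
d(o,\pi(q))\le\max\{d(o,\ell)+1,\ d(o,q)\}.
\end{equation}
Indeed, if $d(\pi(o),\pi(q))\ge2$, no halfspace disjoint from $\ell$ contains both $o$ and $q$. Every hyperplane separating $o$ from $\pi(q)$ then separates $o$ from $q$.

Given a ball $B=B(o,R)$, a \emph{jump} is a segment of a $t$-line or $z$-line with both ends outside $B$. A \emph{jumping path} is a concatenation of jumps and edges outside $B$. The \emph{depth} of a line $\ell$ is $R-d(o,\ell)$. We claim that for large $\rho$, a jumping path from a $t$-line $\ell$ to a different $t$-line or $z$-line $\ell'$, both of depth at least $\rho$, has length at least $cF(\rho)$.

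A $z$-jump of length $n$ can be pushed a distance $n$ in the $y$-direction, away from the gate of $o$ in its flat. This replaces it by a path of length $3n$ outside $B$. So we need only consider paths with $t$-jumps. Let $J(\rho)$ be the least length of such a path, over all choices of $B,\ell,\ell'$. Passing to a subpath, we may assume that no jump lies in $\ell$ or $\ell'$. Fix $\varepsilon>0$ with $(1-\varepsilon)^{d+1}\ge1/2$.

If some jump lies on a line of depth at least $(1-\varepsilon)\rho$, then the portions before and after it each have length at least $J((1-\varepsilon)\rho)$. Otherwise the path avoids $B(o,R-(1-\varepsilon)\rho)$. Let $p$ be the gate in $\ell$ of its terminal vertex. Applying \eqref{gate} to a point of $\ell'$ nearest to $o$ gives $d(o,p)\le R-\rho+2$, so the path avoids $B(p,\varepsilon\rho-2)$. By $(L_F)$,
\[ J(\rho)\ge\min\{2J((1-\varepsilon)\rho),\ cF(\varepsilon\rho-2)\}. \]
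The bound on $d(o,p)$ also gives $J(\rho)\ge1$ for $\rho\ge3$. Since $F(\rho)\le2F((1-\varepsilon)\rho)$, the claim follows by induction.

Now take a path in $G'$ outside $B(1,r)$ from $t'^n$ to a vertex with gate $1$. It crosses every strip dual to an edge of $[1,t'^n]$. Let $q$ be an interior vertex of this segment with $|q|\le r/2$. The two strips at $q$ are attached to $qG$ along $q\langle t\rangle$ and $q\langle z\rangle$. Choose a subpath running from one to the other without crossing either; these subpaths are disjoint for different $q$. An excursion from $qG$ returns through the strip by which it left, so it may be replaced by a jump of no greater length. By the claim, each subpath has length at least $cF(r/2)$. Summing over $q$ proves $(L_{rF})$.
\end{proof}

\subsection{The Base of the Tower}
Let $P=\langle S\mid\mathcal R\rangle$ be a finite presentation with nonempty reduced relators, and let $S_0\subset S$. Let $A=\{a_i:i\in\mathbb Z/M\}$ be a new alphabet. Call the letters of $S_0\cup A$ and their inverses \emph{cheap}. The group $G=G(P,S_0)$ is generated by $S$, $A$, a letter $z$, and a letter $y_x$ for every cheap $x$. Its first relations are the \emph{flat squares}
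\[ [y_x,z]=1\quad(x\text{ cheap}),\qquad y_xx=xy_{x^{-1}}\quad(x\in S_0\cup A). \]
They make $y_x$ commute with both $z$ and $xzx^{-1}$. The remaining relations have the form $u=W_u$, where $W_u$ is a positive word in $A$ of length $7|u|+12$. There is one for each $u$ in the list
\[ xax^{-1}\ \ (x\in S^{\pm1},\,a\in A),\qquad u\in\mathcal R,\qquad y_x,\qquad z. \]
In particular, $xax^{-1}$ equals a word of length $33$ in $A$, whatever $P$ is.

To choose the $W_u$, say that two words $u$ have the same \emph{type} if they differ only in the index of a letter of $A$, including one in a subscript. The number of types does not depend on $M$. Assign distinct powers of two to all pairs consisting of a type and a position in $W_u$. Start $W_u$ with the letter of $A$ involved in $u$, or with $a_0$ if there is none, and let these powers be the successive differences of indices. Take $M$ greater than four times the largest power. Then no two-letter subword occurs twice among the $W_u$, and none has the form $aa$. The corners inside the $W_u$ form a bipartite graph between $A^{-1}$ and $A$. Its girth is at least six, because a sum of two powers of two determines the summands.

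We cut the cell $u=W_u$ into \emph{Rips squares}. Let $p_0,\dotsc,p_{|u|}$ be the vertices along $u$, and $q_0,\dotsc,q_{7|u|+12}$ those along $W_u$. Join $p_i$ to $q_{7i+3}$, $q_{7i+5}$, $q_{7i+7}$ and $q_{7i+9}$, and regard these diagonals as new generators.

\begin{lem}\label{link}
This is a square presentation, and every cycle of length four in its link consists of corners of flat squares. If $t\in S\setminus S_0$, then $t$ and $t^{-1}$ are at distance at least five in the link. The quotient $Q$ of $G$ obtained by killing $z$ and all $y_x$ is hyperbolic.
\end{lem}

\begin{proof}
The diagonals subdivide each original corner at a vertex $p_i$ into five edges. All corners at $t^{\pm1}$ are of this kind. Consider an embedded cycle that avoids these corners. The flat corners form a simple bipartite graph in which distinct cheap letters are at distance four. So the cycle has length at least four if all its corners are flat, at least six if none is, and at least five otherwise.

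The group $Q$ has generators $S\cup A$. Its relators are the $uW_u^{-1}$ for the first two kinds of $u$, together with the words $W_{y_x}$ and $W_z$ of length $19$. Each of the latter has just one cyclic two-letter subword that we have not controlled, so a piece occurring in one of them has length at most three. Any other piece in $uW_u^{-1}$ contains no two consecutive letters from $A^{\pm1}$, so has length at most $|u|+2<(8|u|+12)/6$. Thus the presentation is $C'(1/6)$.
\end{proof}

Killing $A$ gives a further quotient map $Q\to P$.

\section{Proof of the Main Theorem}\label{proofs}

Fix the sequence $(e_n)$, and write
\[ f=f_2,\qquad s(r)=\lceil r^3/f(r)\rceil. \]
Since runs are bounded, there is $\varepsilon>0$ with $r^\varepsilon\le s(r)\le r^{1-\varepsilon}$ for large $r$. Everything we need from $P$ is contained in the next statement.

\begin{lem}\label{key}
There are a finite presentation $P=\langle S\mid\mathcal R\rangle$, a subset $S_0\subset S$ and a generator $t\in S\setminus S_0$ of infinite order with the following properties.
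\begin{enumerate}
\item Every element of $G(P,S_0)$ of length at most $r$ is represented by a word in $S\cup A$ of length $O(f(r)/r)$, in which all but $O(f(r)/r^2)$ letters are cheap.
\item For large $r$, a path in the Cayley graph of $P$ that is labeled by $S_0^{\pm1}$ and passes within $(\log r)^2$ of each of $1,t,\dotsc,t^{s(r)}$ has length at least $cr$.
\end{enumerate}
\end{lem}

Its proof is postponed to Section~\ref{machines}.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{tower} and~\ref{link}, it suffices to prove $(U_f)$ and $(L_f)$ for $G=G(P,S_0)$. We may assume that $r$ is a large integer.

\emph{The upper bound.} Fix a ball $B$ of radius at most $r$, and choose points $\hat q$ as in the proof of Lemma~\ref{tower}. The ball meets each $\langle z,y_x\rangle$-flat in an $\ell^1$-ball of radius at most $r$, or not at all. If $x$ is cheap, choose $n=O(r)$ with $qy_x^n$ and $qy_x^nx=qxy_{x^{-1}}^n$ outside $B$. Traveling in two flats, we join $\hat q$ to $\widehat{qx}$ outside $B$ with length $O(r)$.

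For any $x\in S^{\pm1}$ we can do the same with length $O(r^2)$. One edge suffices if $q$ and $qx$ lie outside $B$. Otherwise fix $a\in A$, put $W=W_{xax^{-1}}$, and write $x=W^nxa^{-n}$ with $n=2r+4$. Since $a$-lines are geodesic, the single $x$-edge of this word, read from $q$, lies outside $B$. Its other $O(r)$ letters are cheap. Now $(U_f)$ follows from Lemma~\ref{key}(1).

\emph{The lower bound.} Let $\gamma$ be a path as in $(L_f)$, of length $\lambda$. After shortening it, we may assume that $\gamma$ is embedded, that it meets $\langle t\rangle$ only at its initial vertex $t^n$, and that only its terminal vertex has gate $1$. We treat $n\ge r$; the case $n\le-r$ is the same. Let $\eta$ be a geodesic from $1$ to the terminal vertex. Every vertex of $\eta$ has gate $1$, so $[1,t^n]$, $\gamma$ and $\eta$ form an embedded loop. Its length is at most $4\lambda$, as $n\le\lambda$ and $|\eta|\le2\lambda$.

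A minimal-area diagram $D$ for this loop is a disc and a $\cato$ square complex. It has at most $2\lambda$ hyperplanes. Call an interior vertex of $D$ \emph{singular} if it lies on a Rips square and maps into $B(1,r/2)$. Singular vertices have valence at least five, by Lemma~\ref{link}. We bound their number in two ways.

Orient the edges of $D$ away from the boundary vertex $1$. Call an edge \emph{fresh} if it is the only edge entering its head. That head is then the gate of $1$ in the halfspace beyond the edge, so distinct fresh edges are dual to distinct hyperplanes. At most two edges enter a vertex, and if two do, they span a square. Consequently an edge leaving $v$ is fresh unless it spans a square with an edge entering $v$.

It follows that an interior vertex of valence $\nu$ emits at least $\nu-3$ fresh edges if it receives a fresh edge, and at least $\nu-4$ otherwise. We can therefore choose edge-disjoint directed paths of fresh edges, one from each singular vertex to $\partial D$. They cannot end on $[1,t^n]$ or $\eta$, whose vertices other than $1$ receive boundary edges. So they end on $\gamma$ and have length at least $r/2$. Hence
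\begin{equation}\label{count}
\#\{\text{singular vertices}\}\le4\lambda/r.
\end{equation}

The subgroup $\langle t\rangle$ is a quasigeodesic in $Q$. For $g\in G$, let $t^{\tau(g)}$ be a point of it nearest to the image of $g$. Then $\tau(t^i)=i$, and $\tau$ varies by at most a constant $C_0$ on each square. Put $s=s(r)$, and choose at least $cr/s$ disjoint integer intervals $I\subset[r/8,r/4]$ of length $5s$. Let $Z_I$ be the set of singular vertices with $\tau\in I$. We claim that $|Z_I|\ge cr$. With \eqref{count}, this gives $\lambda\ge cr^3/s\ge cf(r)$, as required.

We may assume $|Z_I|\le r/100$. Let $L_I\subset\partial D$ be the segment with vertices $t^i$, $i\in I$. Form the union of $L_I$ with all Rips squares on whose vertices $\tau$ takes values in $I$, and let $Y$ be the component containing $L_I$. A vertex of $Y$ within $r/10$ of $L_I$ maps into $B(1,r/2)$ and has gate different from $1$. It is therefore on neither $\gamma$ nor $\eta$, and so belongs to $L_I\cup Z_I$. As $Y$ is connected and $|Z_I|\le r/100$, these are all the vertices of $Y$.

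Walk around the boundary of the unbounded complementary region of $Y$ in the plane. Apart from running along the outside of $L_I$, this walk is a path between the ends of $L_I$, each of whose edges is a side of a square of $D$ not in $Y$. If the $\tau$-values of such an edge are more than $C_0$ from the ends of $I$, that square must be flat. Thus $Y$ contains a path made of sides of flat squares whose endpoints have $\tau$-values differing by at least $4s$. After removing loops, its length is at most $|Z_I|+5s\le r$.

The image of this path in $Q$ is labeled by cheap letters. By hyperbolicity, a geodesic between its endpoints passes uniformly close to $s+1$ consecutive powers of $t$. The path itself passes within $O(\log r)$ of every point of that geodesic \cite[Proposition III.H.1.6]{BH}. Projecting to $P$ and applying Lemma~\ref{key}(2) gives $|Z_I|+5s\ge cr$. Since $s=o(r)$, the claim follows.
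\end{proof}

\begin{proof}[Proof of Corollary~\ref{powers}]
Integer exponents are realized by Macura's groups \cite{Mac}. Otherwise write $\alpha=d+\theta$ with $0<\theta<1$. We need a linear-time sequence whose discrepancy $e_1+\dotsb+e_n-\theta n$ is bounded; its runs are then bounded too.

We can compute $\theta n$ to within one in time polynomial in $\log n$. At stage $j$, prepare a word $u_j$ of length $2^j$ by writing $1$ exactly when its running sum is below this approximation. Every prefix of $u_j$ has discrepancy at most two in absolute value. Fix an integer $q$ with $q\min\{\theta,1-\theta\}\ge2$. Print $2^j$ copies of $u_j$. After each copy, print $q$ ones if the total sum is below the approximation at the current position, and $q$ zeros otherwise. These corrections keep the discrepancy bounded. Stage $j$ takes $O(4^j)$ steps and prints at least $4^j$ terms.
\end{proof}

\subsection{Machines}\label{machines}

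The group $P$ will act on a set containing almost invariant subsets of logarithmic diameter. A long word can be read inside one of these subsets, and doing so rewrites it in terms of a point stabilizer. A cocycle fixes the cost of the rewriting.

\begin{proof}[Proof of Lemma~\ref{key}]
Let $L$ bound the runs of $(e_n)$, and let $k$ be a multiple of $L+1$, to be fixed in Step Three. Implied constants may depend on $k$. Put
\[ b=2^k,\qquad h(m)=e_1+\dotsb+e_{km},\qquad n(m)=m-\lfloor h(m)/k\rfloor. \]
Then
\begin{equation}\label{scales}
2^{h(m)}=f(b^m)/b^{2m},\qquad b^{n(m)}\asymp s(b^m),\qquad h(m)\ge km/(L+1).
\end{equation}
The increments of $n$ are $0$ or $1$, and $n(m')-n(m)\ge(m'-m)/(L+1)-1$ for $m'\ge m$. In particular $\sum_{i\le m}b^{n(i)}\asymp b^{n(m)}$.

\paragraph{Step One: a graph.}
Let $T$ be the tree obtained from a ray $v_0,v_1,\dotsc$, its \emph{spine}, by joining each $v_m$ by one edge to the root of a complete $b$-ary tree $T_m$ of depth $n(m)$. Root $T$ at $v_0$. The vertex $v_m$ and the vertices of $T_m$ have \emph{level} $m$.

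A sequence generated in linear time by a multitape Turing machine can be generated by such a machine in real time, one term per step \cite{FMR}. Apply this to the increments of $h$, and replace each tape by two stacks. Add a stack holding $n(m)$ tokens at time $m$. Finally, allow the machine at any time to enter a new state, in which it pops a token in any of $b$ ways until none remains. The computation tree of this nondeterministic machine is $T$. The stacks start empty, and each move pushes or pops at most one symbol per stack. The \emph{situation} at a vertex, meaning the state and the top symbols, determines the available moves and the change in $h(\text{level})$ under each.

Let
\[ V=\{(v,j): v\in T,\ 0\le j\le\operatorname{level}(v)\},\qquad o=(v_0,0). \]
Join $(v,j)$ to $(v,j+1)$ by a \emph{ruler edge}, and to $(v',j)$ by a \emph{tree edge} for each child $v'$ of $v$. Label the former by the parity of $j$. Label the latter by the index of the child and the parity of the depth of $v$. The edges at any point have distinct labels. Thus each label $\sigma$ defines an involution of $V$, fixing the points with no $\sigma$-edge.

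For $p=(v,j)$, the level of $p$ is that of $v$, and we set $h(p)=h(\operatorname{level}(v))$ and $\rk p=2\operatorname{depth}(v)+j$. Points of level $m$ have rank at most $5m+2$. The ruler edges and the tree edges with $j=0$ form a spanning tree of $V$. Let $u_p$ be the label of the path from $o$ to $p$ in it. Rank increases along this path.

The \emph{color} of $(v,j)$ consists of the following finite data: the situation at $v$; the label of the edge from $v$ to its parent; the parities of $j$ and of the depth of $v$; whether $j=0$; whether $j$ is the level of $v$; and the symbols, possibly blank, lying $j$ places below the tops of the stacks. The color of a point determines which labels occur there, and which move or ruler direction each represents. Colors also propagate locally:
\begin{itemize}
\item[$(\dagger)$] For each $p\ne o$ there are at most four paths of length one or two from $p$, with labels $\omega_i$, whose other vertices have smaller rank and which have the following property. If $q\omega_i$ has the color of $p\omega_i$ for every $i$, then $q$ has the color of $p$.
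\end{itemize}
Suppose first that $p=(v,j)$ has a tree edge to $p^-=(v^-,j)$, where $v^-$ is the parent of $v$. Use the paths to $p^-$, to its ruler neighbors, and to $(v,j-1)$ if $j>0$. The colors at $p^-$ and its neighbors, with the edge label, determine the move, the parities and flags, and the new stack symbols at position $j$. If $j=0$ these give the situation. Otherwise the situation is read at $(v,j-1)$. The remaining points are the $(v_m,m)$ with $m\ge1$. For these use $(v_m,m-1)$ and $(v_{m-1},m-1)$. Their colors give the situation and show that the point is the new end of a ruler on the spine, where all stack symbols are blank.

\paragraph{Step Two: a group.}
Let $\mathbb F$ be free on $w_0,w_1$, and let $\varphi(w_0)=w_0w_1$ and $\varphi(w_1)=w_1w_0$. By Thue's theorem \cite{Thu}, the words $\varphi^j(w_l)$ contain no nonempty cube. Put $\Omega=V\times\{1,\dotsc,5\}$, and call the second coordinate the \emph{sheet}. The following \emph{basic generators} act on $\Omega\times\mathbb F$ on the right, and hence on $\Omega$.
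\begin{itemize}
\item The generator $\sigma^{(i)}$ sends $(p,i,g)$ to $(p\sigma,i,g)$ and is trivial on the other sheets.
\item The generator $w_l^{(i)}$ sends $(p,i,g)$ to $(p,i,g\varphi^{h(p)}(w_l))$ and is trivial on the other sheets.
\item For a union $E\subset V$ of color classes and a $3$-cycle $\pi$, the \emph{switch} $[E,\pi]$ sends $(p,i,g)$ to $(p,i\pi,g)$ if $p\in E$, and fixes it otherwise.
\end{itemize}
We use the notation $[E,\pi]$ for this permutation also when $E$ is arbitrary. For a word $\omega$ in the labels and the $w_l$, let $\omega^{(i)}$ be its copy on sheet $i$. Let $\omega^\Delta$ be obtained by replacing each letter $x$ with $x^{(1)}\dotsm x^{(5)}$.

Let $\kappa$ be the product of all tree-edge labels, once each in some order. Add a generator $t$ acting as $(\kappa w_0)^\Delta$. For each word of length at most five in the basic generators that fixes $(o,1)\in\Omega$, add a generator acting as that word. These last generators form $S_0$, and all the generators together form $S$.

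Let $\mathcal R$ consist of the nonempty reduced words of length at most $\ell_0$ that act trivially on $\Omega\times\mathbb F$. The identities between permutations used below have length bounded in terms of $k$. Choose $\ell_0$ to exceed this bound, so that they are all relators. This defines $P$, with its action, and $G=G(P,S_0)$. The letters of $A$ act trivially.

\paragraph{Step Three: rewriting one letter.}
For $i\ne j$ fix a switch $\pi_{ij}=[V,\pi]$ with $i\pi=j$, and let $\pi_{ii}$ be the empty word. For $\xi=(p,i)$, the word
\[ U_\xi=\pi_{12}\,u_p^{(2)}\,\pi_{2i} \]
takes $(o,1)$ to $\xi$. Define the \emph{cost} of a word $\omega$ at $\xi$ to be the least length of a word in cheap letters equal in $G$ to $U_\xi\,\omega\,U_{\xi\omega}^{-1}$, or infinity if there is none. Cost is subadditive along paths and unchanged by reversing a path. We make three observations.

(a) A letter of $A$ or a relator of $P$ has cost $O(33^{\rk p})$ at $(p,i)$. Indeed, each relator is a word in $A$ in $G$, and conjugating a word in $A$ by a letter of $S^{\pm1}$ multiplies its length by at most $33$.

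(b) A basic generator $x$ has cost $O(33^{\rk p})$ at $(p,i)$ if it is trivial on sheet $i$, or has the form $[V,\pi]$, or moves $(p,i)$ along the spanning tree. The last case takes boundedly many relators. In the first two cases, let $(p,i)x=(p,i')$. Then $\pi_{2i}x\pi_{2i'}^{-1}$ is trivial on sheet $2$, so we can move it past $u_p^{(2)}$ using one relator at each point of the path. The costs from (a) form a geometric series. What remains is a word of length at most five fixing $(o,1)$, which is a letter of $S_0$ up to a relator.

(c) Let $p\in E\subset V$. Suppose each $[E,\pi]$ is represented by a word of bounded length with cost at most $N$ at all five points over $p$. Let $\omega$ be a word of bounded length that acts trivially over $E$, and whose letters are basic generators trivial on a common sheet $j$. Then $\omega$ has cost at most $2N+O(33^{\rk p})$ at every $(p,i)$. For $i=j$ this follows from (b). Otherwise choose $\pi$ with $i\pi=j$, and use the identity $\omega=[E,\pi]\,\omega\,[E,\pi]^{-1}$, which holds because the supports are disjoint.

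Let $N_\nu$ be the greatest cost of a switch at a point of rank at most $\nu$, or of a $\sigma^{(i)}$ at $(p,i)$ where $p$ and $p\sigma$ have rank at most $\nu$. By the choice of $S_0$, $N_0$ is finite. We claim that
\begin{equation}\label{recursion}
N_\nu\le K_0N_{\nu-1}+O(33^\nu),
\end{equation}
where $K_0$ is an absolute constant, independent of $k$ and of the machine. Let $p=(v,j)$ have rank $\nu$.

First consider edges from $p$ to points of smaller rank. The only one not covered by (b) is a tree edge to $p^-$ with $j\ge1$. It lies on a square of $V$ whose other edges are two ruler edges and an edge between points of smaller rank. The label of this square, read from $p^-$, fixes the whole color class of $p^-$. Applying (c) at $p^-$ bounds the cost of the square, and hence that of the edge.

Next consider switches at $p$. Take the words $\omega_i$ from $(\dagger)$, and let $C_i$ be the color class of $p\omega_i$. The word $\omega_i^\Delta[C_i,\pi](\omega_i^\Delta)^{-1}$ acts as $[C_i\omega_i^{-1},\pi]$, and the costs of its letters, read from a point over $p$, have already been bounded. We intersect these sets using commutators, as in Barrington's theorem \cite{Bar}. Every $3$-cycle $\pi$ on five points is a commutator of two $3$-cycles $\pi',\pi''$, and $[E'\cap E'',\pi]$ is then the commutator of $[E',\pi']$ and $[E'',\pi'']$. So for $E=\bigcap_iC_i\omega_i^{-1}$, each $[E,\pi]$ is a product of at most sixteen of the words above and their inverses. By $(\dagger)$, the set $E$ lies in the color class of $p$. Thus (c) bounds the cost of any switch $[E',\pi]$ with $p\notin E'$. If $p\in E'$, use $[E',\pi]=[V,\pi][V\setminus E',\pi]^{-1}$.

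Finally, a label fixing $p$ fixes its color class, so (c) now applies to it. Each of the three steps multiplies the previous bound by an absolute constant and adds $O(33^\nu)$. This proves \eqref{recursion}. Hence $N_\nu=O(K^\nu)$ for an absolute constant $K\ge33$. We now fix $k$ so that
\[ 2^{k/(L+1)}\ge2K^5. \]

It remains to bound $X(p)$, the greatest cost of a $w_l^{(i)}$ at $(p,i)$. Again $X(o)$ is finite. Let $p'$ precede $p=p'\sigma$ in the spanning tree, and put $\delta=h(p)-h(p')\in[0,k]$. On any sheet, the word $\sigma w_l\sigma^{-1}\varphi^\delta(w_l)^{-1}$ acts trivially over the color class of $p'$. By (c),
\[ X(p)\le2^\delta X(p')+O(K^{\rk p}). \]
The path from $o$ to $p$ has $O(m+1)$ points of any given level $m$. Dividing by $2^{h(p)}$ and summing along it gives
\[ 2^{-h(p)}X(p)=O\Bigl(\sum_{m\ge0}(m+1)K^{5m}2^{-h(m)}\Bigr)=O(1), \]
by \eqref{scales} and the choice of $k$. Write $\Omega_m$ for the set of points of level at most $m$. We have shown:
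\begin{itemize}
\item[$(\ddagger)$] A step within $\Omega_m$ by a basic generator or a letter of $A$, or by the inverse of one, has cost $O(2^{h(m)})$.
\end{itemize}

\paragraph{Step Four: proof of (1).}
An element of $G$ of length at most $r$ is a word of length $O(r)$ in the basic generators and $A$. Put $m=\lceil\log_br\rceil$, and cut this word into $O(r/s(r))=O(f(r)/r^2)$ blocks of length at most $b^{n(m)}$.

The only edges of $V$ leaving the levels up to $m$ are the $m+1$ edges over $v_mv_{m+1}$. So each letter takes at most $m+1$ points out of $\Omega_m$, whereas $|\Omega_m|\ge5(m+1)b^{n(m)}$. Since prefixes act injectively, each block $\omega$ can be read from some $\xi$ without leaving $\Omega_m$. Write
\[ \omega=U_\xi^{-1}\,\bigl(U_\xi\,\omega\,U_{\xi\omega}^{-1}\bigr)\,U_{\xi\omega}. \]
By $(\ddagger)$ and \eqref{scales}, the middle factor is a word of $O(r)$ cheap letters. Each $\sigma^{(2)}$ fixes $(o,1)$, so is a bounded word in cheap letters. Thus each outer factor needs $O(m)$ cheap letters and at most two others. Multiplying the blocks proves (1).

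\paragraph{Step Five: proof of (2).}
Fixing the ruler coordinate $j$ and the sheet gives a $t$-invariant copy in $\Omega$ of the subtree of $T$ of levels at least $j$. Follow a point through the letters of $\kappa\kappa\dotsm$. On arriving at a vertex, it leaves by the next edge in the cyclic order of the labels. If this walk closed up, it would cross each of its edges in both directions. It would then use every edge at each vertex it visits, which is impossible in an infinite tree. So $t$ has no finite orbit, and in particular has infinite order.

During one application of $t$, just one point of this subtree crosses the edge into a given $T_m$. Every orbit is infinite and $T_m$ is finite, so the copy of $T_m$ is a single interval of consecutive points in a $t$-orbit.

Let $g_0,\dotsc,g_\lambda$ be a path as in (2), and put $s=s(r)$ and $\Lambda=(\log r)^2$. Since $S_0$ fixes $(o,1)$, the point $\xi=(o,1)g_\mu^{-1}$ does not depend on $\mu$. For $0\le i\le s$ write $t^i=g_{\mu(i)}q_i$ with $|q_i|\le\Lambda$. Then $\xi t^i=(o,1)q_i$ has level $O(\Lambda)$. Hence only $O(\Lambda)$ of the distinct points $\xi,\xi t,\dotsc,\xi t^s$ lie on the spine.

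Choose $m_0=\lfloor\log_br\rfloor-C$, with the constant $C$ large enough that $\sum_{m<m_0}|T_m|\le s/4$. By \eqref{scales}, for $m\ge m_0$ we have $|T_m|\ge cs$ and $2^{h(m)}\ge cr/s$. At least $s/2$ of our points lie in such trees. Each tree that they meet is either traversed completely or contains $\xi$ or $\xi t^s$. Therefore some $T_m$ with $m\ge m_0$ contains $\xi t^i,\dotsc,\xi t^{i+s'}$ with $s'\ge cs$.

Apply both sides of
\[ t^{s'}=q_i^{-1}\,\bigl(g_{\mu(i)}^{-1}g_{\mu(i+s')}\bigr)\,q_{i+s'} \]
to $(\xi t^i,1)\in\Omega\times\mathbb F$, and compare $\mathbb F$-coordinates. The left side gives the reduced word $\varphi^{h(m)}(w_0)^{s'}$, of length $s'2^{h(m)}$. On the right, the middle factor is a word of length at most $\lambda$ in $S_0$ read at $(o,1)$, so it contributes an element of length $O(\lambda)$. The outer factors contribute $O(\Lambda)$ words of the form $\varphi^j(w_l)^{\pm1}$.

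In the Cayley tree of $\mathbb F$, these contributions together cover the segment labeled $\varphi^{h(m)}(w_0)^{s'}$. A cube-free word overlaps that segment in length less than $3\cdot2^{h(m)}$. Since $\Lambda=o(s)$, we conclude that
\[ \lambda\ge c\bigl(s'-O(\Lambda)\bigr)2^{h(m)}\ge cr.\qedhere \]
\end{proof}

\begin{thebibliography}{FMR70}

\bibitem[Bar89]{Bar}
D.~A. Barrington.
Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$.
{\em J. Comput. System Sci.}, 38:150--164, 1989.

\bibitem[BD14]{BD}
J.~Behrstock and C.~Dru\c tu.
Divergence, thick groups, and short conjugators.
{\em Illinois J. Math.}, 58:939--980, 2014.

\bibitem[BH99]{BH}
M.~R. Bridson and A.~Haefliger.
{\em Metric spaces of non-positive curvature}.
Springer, 1999.

\bibitem[BT21]{BT1}
N.~Brady and H.~C. Tran.
Divergence of finitely presented groups.
{\em Groups Geom. Dyn.}, 15:1331--1361, 2021.

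\bibitem[BT22]{BT2}
N.~Brady and H.~C. Tran.
Divergence of finitely presented subgroups of CAT(0) groups.
{\em Pacific J. Math.}, 316:1--52, 2022.

\bibitem[CS11]{CS}
P.-E. Caprace and M.~Sageev.
Rank rigidity for CAT(0) cube complexes.
{\em Geom. Funct. Anal.}, 21:851--891, 2011.

\bibitem[FMR70]{FMR}
P.~C. Fischer, A.~R. Meyer, and A.~L. Rosenberg.
Time-restricted sequence generation.
{\em J. Comput. System Sci.}, 4:50--73, 1970.

\bibitem[Ger94]{Ger}
S.~M. Gersten.
Quadratic divergence of geodesics in CAT(0) spaces.
{\em Geom. Funct. Anal.}, 4:37--51, 1994.

\bibitem[Gro93]{Gro}
M.~Gromov.
Asymptotic invariants of infinite groups.
In {\em Geometric group theory, Vol.~2}, London Math. Soc. Lecture Note Ser. 182. Cambridge Univ. Press, 1993.

\bibitem[KL98]{KL}
M.~Kapovich and B.~Leeb.
3-manifold groups and nonpositive curvature.
{\em Geom. Funct. Anal.}, 8:841--852, 1998.

\bibitem[Lev20]{Lev}
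I.~Levcovitz.
Characterizing divergence and thickness in right-angled Coxeter groups.
arXiv:2007.13796, 2020.

\bibitem[Lym23]{Lym}
R.~A. Lyman.
Some new CAT(0) free-by-cyclic groups.
{\em Michigan Math. J.}, 73, 2023.

\bibitem[Mac13]{Mac}
N.~Macura.
CAT(0) spaces with polynomial divergence of geodesics.
{\em Geom. Dedicata}, 163:361--378, 2013.

\bibitem[Rip82]{Rip}
E.~Rips.
Subgroups of small cancellation groups.
{\em Bull. London Math. Soc.}, 14:45--47, 1982.

\bibitem[SBR02]{SBR}
M.~V. Sapir, J.-C. Birget, and E.~Rips.
Isoperimetric and isodiametric functions of groups.
{\em Ann. of Math. (2)}, 156:345--466, 2002.

\bibitem[Thu12]{Thu}
A.~Thue.
\"Uber die gegenseitige Lage gleicher Teile gewisser Zeichenreihen.
{\em Norske Vid. Selsk. Skr. I Mat.-Nat. Kl.}, 1:1--67, 1912.

\bibitem[Wis98]{Wis98}
D.~T. Wise.
Incoherent negatively curved groups.
{\em Proc. Amer. Math. Soc.}, 126:957--964, 1998.

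\bibitem[Wis12]{Wis12}
D.~T. Wise.
{\em From riches to raags: 3-manifolds, right-angled Artin groups, and cubical geometry}.
CBMS Regional Conference Series 117. Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
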